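\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbf C}
\newcommand\EE{\mathbf E}
\newcommand\cH{\mathcal H}
\newcommand\cC{\mathcal C}
\newcommand\cG{\mathcal G}
\newcommand\cJ{\mathcal J}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\sD{\mathsf D}
\newcommand\sR{\mathsf R}
\newcommand\eps{\varepsilon}
\newcommand\step[2]{\smallskip\noindent\textbf{Step #1} (#2).\ }

\begin{document}

\title[Analyticity of crack fronts]{Analyticity of crack fronts for minimizers of the Mumford--Shah functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension $n\ge3$, the edge of the discontinuity set of a Mumford--Shah minimizer is a real analytic manifold wherever that set is close to a half-hyperplane in the Hausdorff distance. The discontinuity set is of class $C^{2,\beta}$ up to its edge, for an explicit $\beta\approx0.389$. The proof starts from a Weiss-type energy and a decay estimate obtained by compactness, following the approach of Garofalo, Petrosyan, Pop and Smit Vega Garcia \cite{GPPS} to the fractional obstacle problem. Analyticity then comes from a Schauder estimate in coordinates adapted to the edge.
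\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns minimizers of the Mumford--Shah energy
\begin{equation}\label{MS}
\int_{V\setminus K}|\nabla u|^2+\cH^{n-1}(K\cap V),\qquad n\ge3 .
\end{equation}
Here $K$ is relatively closed in an open set $\Omega\subset\RR^n$ and $u\in W^{1,2}_{\rm loc}(\Omega\setminus K)$. The pair $(u,K)$ is a \emph{minimizer} if, for every open $V\Subset\Omega$, the energy \eqref{MS} is finite and no modification supported in a compact subset of $V$ lowers it. We always take $K$ to be reduced, that is, equal to the support of $\cH^{n-1}|_K$. In fracture mechanics $K$ is a crack, and its edge is called the front.

\subsection{The model crack front}
Write $x=(y,z)\in\RR^2\times\RR^m$, where $m=n-2$ and $y=y_1+iy_2=re^{i\theta}$. The model is
\[
u_0=b\,r^{1/2}\sin(\theta/2)\quad(|\theta|<\pi),\qquad K_0=\{y_2=0,\ y_1\le0\},\qquad b=\sqrt{2/\pi}.
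\]
Its planar section is the \emph{crack tip}. A \emph{flat front} is a pair obtained from $(u_0,K_0)$ by a rigid motion, the addition of a constant, and possibly a change of sign. As at a regular free boundary point of the thin obstacle problem, the profile is homogeneous, depends on two variables, and lives on the complement of a half-hyperplane. The difference is that the slit is now unknown, as well as its edge.

\subsection{Main results}
Let $\CC_s=\{|y|<s,\ |z|<s\}$.

\begin{defn}
Two sets are \emph{$\eps$-close in $V$} if every point of $V$ that belongs to one of them is within distance $\eps$ of the other.
\end{defn}

\begin{thm}[Analyticity of the front]\label{T1}
There is $\eps=\eps(n)>0$ with the following property. Let $(u,K)$ be a minimizer in $\CC_1$ such that $K$ is $\eps$-close to $K_0$ in $\CC_1$. Then $K\cap\CC_{1/2}$ is a $C^1$ hypersurface with boundary, and its boundary is
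\[
\Gamma=\{(\gamma(z),z):|z|<1/2\},\qquad\text{with $\gamma$ real analytic.}
\]
At each point of $\Gamma$ the blowup is unique and is a flat front. The tangent hyperplane of $K$ and the value of $u$ are real analytic along $\Gamma$.
\end{thm}

In particular, the points of $K$ at which some blowup is a half-hyperplane form an analytic manifold of dimension $n-2$, which is relatively open in the singular part of $K$.

We briefly recall what is known. Near a hyperplane, $K$ is a smooth hypersurface by the work of Ambrosio, Fusco and Pallara \cite{AFP}. Koch, Leoni and Morini \cite{KLM} showed that it is analytic there, as De Giorgi had conjectured. Lemenant \cite{L2} proved regularity near the singular minimal cones of $\RR^3$. In the plane, Bonnet and David \cite{BD} proved that the crack tip is a minimizer, and regularity up to the tip is due to Andersson and Mikayelyan \cite{AM} and De Lellis, Focardi and Ghinassi \cite{DFG}. Proofs of the planar Mumford--Shah conjecture have recently appeared \cite{De,O}; we do not use them. For $n\ge3$, the literature on fronts that we know of concerns global minimizers whose crack lies in a half-plane \cite{L1,L3} and stationary pairs with a flat crack \cite{LM}. Theorem~\ref{T1} is the counterpart at the front of the theorem of \cite{KLM}. The corresponding results for thin obstacle problems are in \cite{KPS,KRS}.

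In the direction transversal to the front the crack has an expansion with non-integer powers. Set
\begin{equation}\label{P}
P(\kappa)=\Big(\kappa^2-\frac14\Big)\sin\pi\kappa+\frac2\pi\,\kappa\cos\pi\kappa ,
\end{equation}
let $\kappa_1$ be the zero of $P$ in $(3/2,2)$, and let $\beta=\kappa_1-3/2\approx0.389$.

\begin{thm}[Regularity of the crack up to the front]\label{T2}
Under the hypotheses of Theorem~\ref{T1}, $K\cap\CC_{1/2}$ is of class $C^{2,\beta}$ up to $\Gamma$. Near each point of $\Gamma$ there are analytic coordinates in which $K$ is the graph over $K_0$ of a function
\[
a_0(z)r^2+a_1(z)r^{2+\beta}+O(r^{a})\qquad\text{for every }a<5/2,
\]
with $a_0$ and $a_1$ smooth.
\end{thm}

We treat only the energy \eqref{MS}, without a fidelity term.

From \cite{GPPS}, which builds on Weiss \cite{W}, we take the following plan. One compares the solution with the model through a boundary adjusted energy, proves a definite improvement by compactness, and analyzes the limiting linear problem on the slit domain by differentiating along the edge. No Weiss monotonicity formula is available for \eqref{MS}, so we use the Weiss energy on planar slices. This step, and the need for an estimate excluding concentration at the axis, are modeled on Simon's work \cite{S1} on cylindrical cones. The planar linearized system and the function \eqref{P} go back to \cite{AM,DFG}. For analyticity we use Angenent's device of introducing a parameter \cite{An}, as is done in \cite{KRS}, together with Simon's scaling proof of Schauder estimates \cite{S2}.

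\subsection{Outline of the article}
Section~\ref{S2} collects known facts and describes flat minimizers away from the axis. Section~\ref{S3} introduces the Weiss-type energy and estimates the failure of homogeneity near the axis. Section~\ref{S4} contains the decay estimate that takes the place of the epiperimetric inequality. The main theorems are proved in Section~\ref{S5}. Appendix~\ref{SA} treats the linearized problem.

\subsection{Notations and conventions}
The \emph{axis} is $\{y=0\}$. We write $D_s$ and $B_s$ for balls in $\RR^2$ and $\RR^m$, and set $\CC_s(x_0)=x_0+\CC_s$ and $\nabla'=(\partial_r,\nabla_z)$. The unit normal of $K$ is $\nu=(\nu_y,\nu_z)$, and $y$ also denotes the vector $(y,0)$. The rescaling of $u$ at $x_0$ and scale $s$ is $s^{-1/2}u(x_0+s\,\cdot)$; it is again a minimizer. We call $K$ \emph{$\eps$-flat in $\CC_s(x_0)$} if it is $\eps s$-close there to a half-hyperplane whose edge is the parallel to the axis through $x_0$. We fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[3/2,\infty)$, and put $\chi_\rho(r)=\chi(r/\rho)$. Constants depend only on $n$ unless indicated.

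\subsection{Function spaces}
Throughout, $\alpha=1/4$. Let $\cC_0=C^\alpha(\RR^m;C^1[-\pi,\pi])$. For a continuous function $g(r,\theta,z)$ on $[0,\infty)\times[-\pi,\pi]\times\RR^m$ let $g_0=g|_{r=0}$. We say that $g\in\cC$ if
\[
\|g\|_{\cC}=\|g_0\|_{\cC_0}+\|g-g_0\|_{C^\alpha}<\infty ,
\]
where the last norm refers to the path distance of $\RR^n\setminus K_0$. Since $|g-g_0|\le\|g\|_\cC\, r^\alpha$, the space $\cC$ is a Banach algebra.

We write $g=\cO(r^a)$ if $g$ and all its derivatives in $(\log r,\theta,z)$ are $O(r^a)$. For a pair $X=(w,\psi)$, the notation $X=\cO(r^a)$ means that $w$ and $r^{1/2}\psi$ are $\cO(r^a)$.

\section{Flat minimizers and their rescalings}\label{S2}

\subsection{Known results}
To a minimizer we associate the energy measure, the stress tensor, and the tilt measure
\begin{gather*}
\mu=|\nabla u|^2dx+\cH^{n-1}|_K,\qquad
\mathcal T=\mu I-2\nabla u\otimes\nabla u\,dx-\nu\otimes\nu\,\cH^{n-1}|_K,\\
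T=2|\nabla_zu|^2dx+|\nu_z|^2\cH^{n-1}|_K .
\end{gather*}
A \emph{topological minimizer} is minimal only among those modifications in a ball that keep separated any two points outside the ball which $K$ separates. We use four results.

\begin{enumerate}
\item[(K1)] \cite{AFP,Da} For a topological minimizer, $K$ is rectifiable and a ball of radius $s$ in $\Omega$ has $\mu$-measure at most $Cs^{n-1}$. Moreover $\operatorname{div}\mathcal T=0$, and $\int\nabla u\cdot\nabla(\phi\,g(u))=0$ for $\phi\in C^1_c$ and $g$ bounded and Lipschitz.
\item[(K2)] \cite[\S\S37--38]{Da} A sequence of minimizers, in domains exhausting $\Omega$, has a subsequence converging to a reduced topological minimizer $(u,K)$. Here $K_j\to K$ locally in the Hausdorff sense, $\nabla u_j\to\nabla u$ locally uniformly off $K$, and each of the two parts of $\mu_j$ converges weakly to the corresponding part of $\mu$.
\item[(K3)] \cite[Chapters 7--8]{AFP} Suppose that, in a unit ball centered on $K$, a minimizer has small Dirichlet energy and $K$ lies near a hyperplane. Then in a smaller concentric ball $K$ is a $C^{1,1/4}$ graph with uniform bounds. Schauder theory then bounds all derivatives of this graph, and of $\nabla u$ on either side.
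\item[(K4)] \cite{BD}, see also \cite{DF,DDF}. The crack tip is a minimizer in $\RR^2$. Conversely, let $(u,K)$ be a topological minimizer in $\RR^2$ such that all components of $K$ but at most one lie in a compact set. Then $K$ is empty, a line, or three half-lines, or else $(u,K)$ is a crack tip up to the symmetries above.
\end{enumerate}

\subsection{Graphical pairs}
A pair is \emph{graphical over} $G\subset(0,\infty)\times\RR^m$ if the part of $K$ where $(r,z)\in G$ is a smooth graph $\theta=\pi+\psi(r,z)$. We then set
\[
v(r,\theta,z)=u(re^{i(\theta+\psi)},z)\quad(|\theta|\le\pi),\qquad U=(v,\psi),\qquad U_0=(u_0,0).
\]
With $D_a=\partial_a-\psi_a\partial_\theta$ for $a\in\{r,z_1,\dots,z_m\}$ and $Q=(1+r^2|\nabla'\psi|^2)^{1/2}$, the Euler--Lagrange equations are
\begin{equation}\label{EL}
\begin{gathered}
\sum_aD_a^2v+\frac{D_rv}r+\frac{v_{\theta\theta}}{r^2}=0,\qquad
v_\theta=r^2\sum_a\psi_aD_av\quad\text{at }\theta=\pm\pi,\\
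\sum_a\partial_a\Big(\frac{r^2\psi_a}Q\Big)=r\Big[\sum_a(D_av)^2+\frac{v_\theta^2}{r^2}\Big]_{\theta=-\pi}^{\theta=\pi}.
\end{gathered}
\end{equation}
Let $\sR U=(rv_r-v/2,\ r\psi_r)$. Since \eqref{EL} is invariant under translations in $z$ and under rescaling, $\partial_{z_i}U$ and $\sR U+z\cdot\nabla_zU$ solve its linearization at $U$. We also have
\begin{equation}\label{dict}
\begin{aligned}
\nabla_zu&=\nabla_zv-v_\theta\nabla_z\psi,& |\nu_z|&=r|\nabla_z\psi|/Q,\\
y\cdot\nabla u-u/2&=rv_r-v/2-v_\theta\,r\psi_r,\qquad& |y\cdot\nu|&=r^2|\psi_r|/Q .
\end{aligned}
\end{equation}

\begin{lem}[Interior estimates]\label{Lint}
If $X$ solves the linearization of \eqref{EL} at $U$ over $G$, and $G'\Subset G$, then $\|X\|_{C^k(G')}\le C\|X\|_{L^2(G)}$. The constant depends on $k$, $G$, $G'$ and on bounds for the derivatives of $U$.
\end{lem}

\begin{proof}
Write $X=(w,\dot\psi)$ and $\xi=w-v_\theta\dot\psi$. In the original variables $\xi$ is harmonic, and its Neumann data are of first order in $\dot\psi$. The function $\dot\psi$ solves a second order elliptic equation whose right side is of first order in $\xi$. Up to $L^2$ norms and a shrinking of the domain, Schauder estimates bound $\xi$ in $C^{k,\alpha}$ by $\dot\psi$ in $C^{k,\alpha}$, and $\dot\psi$ in $C^{k,\alpha}$ by $\xi$ in $C^k$, for $k\ge1$. Interpolation and the usual absorption argument finish the proof.
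\end{proof}

A \emph{Jacobi field} is a solution $X=(w,\psi)$ of the linearization at $U_0$. In terms of $\xi=w-u_{0\theta}\psi$ and $f=r\psi$, this system reads
\begin{equation}\label{Jac}
\begin{gathered}
\Delta\xi=0,\qquad \xi_\theta(\pm\pi)=\pm\tfrac b2\,r\partial_r(r^{1/2}\psi),\\
f_{rr}+\Delta_zf=b\,r^{-1/2}\big(\xi_r(\pi)+\xi_r(-\pi)\big).
\end{gathered}
\end{equation}
We use the norm $\|X\|_V^2=\int_V\xi^2\,dx+\frac12\int_{K_0\cap V}f^2\,dr\,dz$.

Next we define four fluxes through the circle of radius $r$ in the slice $z$. Let $g=u_{y_1}-iu_{y_2}$, and let $\tau$ be the outward unit tangent to the slice of $K$ at the point $y_*$ where it meets the circle. Set
\[
\cJ_0=\int_{\partial D_r}u_r,\qquad \cJ_1-i\cJ_2=i\oint g^2dy+\bar\tau,\qquad
\cJ_3=\operatorname{Re}\Big(iy_*\bar\tau-\oint yg^2dy\Big).
\]
Let $(u,K)$ be a minimizer in $\CC_4$, let $\rho\le1$ and $\zeta\in C_c^\infty(B_2)$. Suppose that the pair is graphical, with $Q\le2$, on the support of $\zeta(z)\chi_\rho'(r)$. Then
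\begin{equation}\label{flux}
\Big|\iint\zeta\,\chi_\rho'\,\cJ_i\,dr\,dz\Big|\le C_\zeta\Big(\sqrt{\rho\,T(\CC_3)}+\frac{T(\CC_3)}\rho\Big),\qquad i=0,\dots,3 .
\end{equation}
To see this, test the equation for $u$ with $\zeta\chi_\rho$, and test $\operatorname{div}\mathcal T=0$ with $\zeta\chi_\rho$ times $e_1$, $e_2$ and $iy$. The terms containing $\chi_\rho'$ give the fluxes, up to an error bounded by $CT(\CC_3)/\rho$. The terms containing $\nabla\zeta$ are estimated by the Cauchy--Schwarz inequality and the bound $\mu(D_{2\rho}\times B_2)\le C\rho$.

\begin{lem}[Convergence to the model]\label{Lconv}
Let $(u_j,K_j)$ be minimizers with $K_j\to K_0$ locally in $\Omega$, where $\Omega=\CC_s$ or $\Omega=\RR^n$.
\begin{enumerate}
\item[(a)] On compact sets away from the axis the pairs are eventually graphical, $\psi_j\to0$ in every $C^k$, and all derivatives of $v_j$ are bounded.
\item[(b)] If $\Omega=\RR^n$, then after changing signs and adding constants, $U_j\to U_0$ in $C^\infty_{\rm loc}(\{r>0\})$.
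\end{enumerate}
\end{lem}

\begin{proof}
By (K2) we may assume that there is a limit $(u,K_0)$. The function $u$ is harmonic with zero Neumann data, so it is smooth up to each face of $K_0$ away from the axis. Since the Dirichlet energies converge, (K3) applies to $u_j$ at small scales. This proves (a).

For (b), which is in \cite{L1} when $n=3$, we take difference quotients in $z$. Caccioppoli's inequality gives $\int_{\CC_R}|\nabla\nabla_z^ku|^2\le C_kR^{n-1-2k}$, so $\nabla u$ is a polynomial in $z$. If its degree is $d$, then $\int_{\CC_R}|\nabla u|^2\ge cR^{n-2+2d}$ for large $R$, and therefore $d=0$. Thus $\nabla_zu$ is constant, and it vanishes by (K1). A Fourier series in $\theta$ now gives $u=au_0+c$. For this pair $T=0$ and $\cJ_1=a^2-1$, so $a=\pm1$ by \eqref{flux}.
\end{proof}

\section{A Weiss-type energy and the homogeneity defect}\label{S3}

Let $M\ge3$ be a dimensional constant, to be fixed in Section~\ref{S4}, and let $\bar u$ be the truncation of $u$ at the levels $\pm M$. The \emph{homogeneity defect} is the measure
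\[
N=2(y\cdot\nabla u-\bar u/2)^2dx+(y\cdot\nu)^2\cH^{n-1}|_K .
\]
We first show that $N$ controls $T$, and then we estimate $N$ near the axis.

\subsection{Weiss-type energy}
In this subsection $(u,K)$ is a minimizer in $\CC_4$ which is graphical over $G=[1,3/2]\times B_{3/2}$, and $h=\|U-U_0\|_{C^1(G)}$ is small. Let $K_z$ be the slice of $K$.

\begin{defn}
For $(s,z)\in G$, the \emph{Weiss-type energy} of the slice $z$ is
\[
W(s,z)=\frac{E(s,z)}s-\frac1{2s^2}\int_{\partial D_s}u^2,\qquad E(s,z)=\int_{D_s}|\nabla_y\bar u|^2+\cH^1(K_z\cap D_s).
\]
\end{defn}

For the crack tip $E=2s$ and $\int_{\partial D_s}u_0^2=2s^2$, so $W=1$.

\begin{lem}\label{LW}
We have $W(s,z)\ge1-Ch^2$.
\end{lem}

\begin{proof}
Keep $(\bar u,K_z)$ in $D_s$. Extend it by the graphical pair $U_0+(2-r/s)(U-U_0)(s,\cdot,z)$ for $s\le r\le2s$, and by the crack tip for $r\ge 2s$. The energy on the annulus is
\[
\iint\big((v_r-\psi_rv_\theta)^2+r^{-2}v_\theta^2\big)\,r\,d\theta\,dr+\int(1+r^2\psi_r^2)^{1/2}dr .
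\]
Expand it at $U_0$. The term linear in $\psi$ vanishes by parity in $\theta$. The term linear in $w=v-u_0$ integrates by parts to
\[
-\frac1s\int_{\partial D_s}u_0w=s-\frac1{2s}\int_{\partial D_s}u^2+O(h^2).
\]
The total energy in $D_{2s}$ is thus $sW+3s+O(h^2)$. By (K4) it is at least $4s$.
\end{proof}

\begin{prop}[The defect controls the tilt]\label{Prev}
We have $T(\CC_1)\le C\big(N(\CC_{3/2})+h^2\big)$.
\end{prop}

\begin{proof}
Let $\zeta=\chi(|z|)$, $\phi=\chi(r)\zeta^2$ and $\bar\mu=|\nabla\bar u|^2dx+\cH^{n-1}|_K$. Test $\operatorname{div}\mathcal T=0$ with $\phi y$, test the equation for $u$ with $\phi\bar u$, and add. The result is
\begin{multline*}
\int\phi\,dT+\int\phi\,d\bar\mu+\int y\cdot\nabla\phi\,d\mu\\
=2\int(y\cdot\nabla u-\bar u/2)\,\nabla u\cdot\nabla\phi+\int_K(y\cdot\nu)(\nu\cdot\nabla\phi).
\end{multline*}
On the right, the terms containing $\nabla\zeta$ are at most $\frac12\int\phi\,dT+CN(\CC_{3/2})$. By the coarea formula, $\int\phi\,d\bar\mu\ge\iint\zeta^2|\chi'(s)|E(s,z)\,ds\,dz$. All other terms are supported over $G$. Collecting them gives
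\[
\frac12\int\phi\,dT+\iint\zeta^2|\chi'(s)|\,s\,\big(W(s,z)-1+I(s,z)\big)\,ds\,dz\le CN(\CC_{3/2})+Ch^2,
\]
where
\[
I=\int_{\partial D_s}\Big(u_r-\frac u{2s}\Big)^2-\frac1s\int_{-\pi}^\pi\Big(v_\theta^2-\frac{v^2}4\Big)d\theta .
\]
The last integral is unchanged if $v$ is replaced by $v-u_0$, so $I=O(h^2)$. We conclude by Lemma~\ref{LW}.
\end{proof}

\subsection{The homogeneity defect near the axis}
The first lemma says that flatness persists at all scales at which the tilt is small.

\begin{lem}[Persistence of flatness]\label{Lflat}
For every $\eps>0$ there is $\eps'\in(0,1)$ with the following property. Let $(u,K)$ be a minimizer in $\CC_2$, with $K$ $\eps'$-close to $K_0$ there. Let $r_*>0$ and suppose that $T(D_2\times B_s)\le\eps's^{n-1}$ for $r_*\le s\le1$. Then there is $p\in D_\eps$ such that $K$ is $\eps$-flat in $\CC_s(p,0)$ for $r_*\le s\le1$.
\end{lem}

\begin{proof}
Fix a large absolute constant $C_*$ and then a small $\eps''\ll\eps$. Call $p_0=0,p_1,\dots,p_k$ a chain if $K$ is $\eps''$-flat in each $\CC_{2^{1-i}}(p_i,0)$ and $|p_i-p_{i-1}|\le C_*\eps''2^{-i}$. For such a chain, $K$ is $C\eps''$-flat in $\CC_s(p_k,0)$ for $2^{-k}\le s\le1$. It is therefore enough to find a chain with $2^{-k}\le r_*$.

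Suppose that this fails along a sequence with $\eps'_j\to0$. Take longest chains, of lengths $k_j$. Then $k_j\to\infty$. Rescale at $(p_{k_j},0)$ by $2^{-k_j}$. By (K2) we obtain in the limit a topological minimizer in $\RR^n$, and the rescaled measures $T_j$ tend to $0$ locally. Testing $\operatorname{div}\mathcal T_j=0$ with $\phi e_{z_i}$ gives $|\int\partial_{z_i}\phi\,d\mu_j|\le C_\phi T_j(\operatorname{supp}\phi)^{1/2}$. Hence the limit measure is invariant in $z$, and the limit pair has the form $(u(y),J\times\RR^m)$.

The pair $(u,J)$ is a topological minimizer in $\RR^2$. Otherwise, use a better planar competitor in $D_R\times B_L$ and add the wall $\overline{D_R}\times\partial B_L$. This gains an amount of order $L^m$ and costs an amount of order $L^{m-1}$.

By Lemma~\ref{Lconv}(a) and flatness at all large scales, $J\setminus D_1$ is a single unbounded curve. By (K4), $J$ is a half-line. Its tip $q$ satisfies $|q|\le C_*\eps''/2$, by flatness in $\CC_2$. For large $j$, the point $p_{k_j}+2^{-k_j}q$ extends the chain. This is a contradiction.
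\end{proof}

In the slice $z=0$ we measure the defect at scale $s$ by
\[
d(s)=s^{-1/2}\sup_{\partial D_s\setminus K}|y\cdot\nabla u-u/2|+s^{-1}\sup_{\partial D_s\cap K}|y\cdot\nu| .
\]

\begin{lem}[Growth of the defect]\label{Lgrowth}
There are $\eps_0,\sigma_0\in(0,1/4)$ and $C_0$ with the following property. Let $(u,K)$ be a minimizer in $\CC_1$, let $0<r_*\le\sigma_0$, and let $\Lambda\ge r_*^{3/4}$. Suppose that $K$ is $\eps_0$-flat in $\CC_s$ and $T(\CC_s)\le\Lambda^2s^{n-5/2}$ for $r_*\le s\le1$. Then
\[
d(s)\le C_0\,s^{-3/4}\Big(\Lambda+\sup_{[\sigma_0,1/2]}d\Big),\qquad r_*\le s\le1/2 .
\]
\end{lem}

\begin{proof}
Otherwise there are counterexamples with $\eps_0=\sigma_0=1/j$ and $C_0=j$. Let $s_j$ maximize $s^{3/4}d(s)$ on $[r_*,1/2]$, and put $d_j=d(s_j)$. Then $s_j<1/j$ and $d_j\ge j\Lambda s_j^{-3/4}$. Rescale by $s_j$. By Lemma~\ref{Lconv}(b), after a rotation and a change of sign, $U_j-(c_j,0)\to U_0$ for suitable constants $c_j$.

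Suppose that $s_j/r_*$ is bounded along a subsequence. Then $d_j\to\infty$. Moreover $d_j=|c_j|/2+o(1)$ and $d(2s_j)=2^{-1/2}d_j+o(1)$. Since $2^{3/4}2^{-1/2}>1$, this contradicts the choice of $s_j$.

Thus $s_j/r_*\to\infty$. The rescaled tilt measures are $o(d_j^2)$ on compact sets. By \eqref{dict} and Lemma~\ref{Lint}, $\nabla_zU_j/d_j\to0$ in $C^\infty_{\rm loc}(\{r>0\})$. The fields $Z_j=(\sR U_j+z\cdot\nabla_zU_j)/d_j$ are locally bounded on $\{z=0\}$ by the choice of $s_j$, and $\nabla_zZ_j\to0$. By Lemma~\ref{Lint} they subconverge smoothly to a Jacobi field that is independent of $z$ and satisfies
\[
r^{-1/2}\sup_\theta|\xi|+|\psi|\le r^{-3/4}\qquad(0<r<\infty),
\]
with equality at $r=1$. This field is $\cO(r^{-1/4})$, so it vanishes by Lemma~\ref{Lplanar}(b). This is a contradiction.
\end{proof}

\section{A decay inequality for the excess}\label{S4}

Let $\sigma$ and $\eps_1$ be small dimensional constants, to be fixed below, and let $A=[\sigma,3]\times\overline{B_3}$.

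\begin{defn}
A minimizer in $\CC_4$ is \emph{normalized} if $K$ is $\eps_1$-close to $K_0$ in $\CC_4$. We take $\eps_1$ so small that such a pair is graphical over $A$. Its \emph{excess} is
\[
\EE(u)=T(\CC_3)+\|U-U_0\|_{C^1(A)}^2 .
\]
\end{defn}

\begin{thm}[Decay of the excess]\label{Tdecay}
There are $\lambda,\delta_0\in(0,1)$ and $C$ with the following property. Let $(u,K)$ be normalized, with $\EE(u)\le\delta^2$ and $0<\delta\le\delta_0$. Let $\Pi=\{z=Ly\}$, where $L$ is linear and $|L|\le1$. Then there are $x_1\in\Pi$, a rotation $R$ and $c\in\RR$, with $|x_1|+|R-I|+|c|\le C\delta$, such that
\[
\tilde u(x)=\lambda^{-1/2}\big(u(x_1+\lambda Rx)-c\big)
\]
is normalized and $\EE(\tilde u)\le\lambda^{2\alpha}\delta^2$. Moreover $u$ is graphical over $A'=[\lambda\sigma/8,1]\times\overline{B_1}$, and $\|U-U_0\|_{C^2(A')}\le C\delta$.
\end{thm}

The proof rests on the next proposition. Admissible and rigid Jacobi fields are defined in Definition~\ref{Dadm}.

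\begin{prop}\label{Pblow}
Let $(u_j,K_j)$ be normalized, with $\EE(u_j)\le\delta_j^2$ and $0<\delta_j\to0$. Over compact subsets of $(0,3)\times B_2$ the pairs are eventually graphical. Along a subsequence, $X_j=(U_j-U_0)/\delta_j$ converges there in every $C^k$ to a Jacobi field $X$ that is admissible in $\CC_2$. Moreover
\begin{equation}\label{blow}
\|X\|_{\CC_2}\le C,\qquad\limsup_j\delta_j^{-2}\,T_j(\CC_1)\le C\|X\|_{\CC_2}^2 .
\end{equation}
\end{prop}

\begin{proof}
We drop the index $j$ and take it large. Let $\eps=\min\{\eps_0,\sigma/100\}$, let $\eps'$ be given by Lemma~\ref{Lflat}, and require $\eps_1\le\eps'$.

\step{1}{A center in each slice}
Define the measure $\mathfrak m(B)=T(D_3\times B)+\delta^2|B|$ on $B_3$. For $z\in B_2$ and $s\le1$ set
\begin{gather*}
e(z,s)=s^{1-n}\,\mathfrak m\big(\overline{B_s(z)}\big),\qquad r_*(z)=\max\{s:e(z,s)\ge\eps'\},\\
\Lambda(z)^2=\frac1{\eps'}\sup_{r_*(z)\le s\le1}s^{3/2}e(z,s).
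\end{gather*}
Then $0<r_*\le C\delta^{2/(n-1)}$, $e(z,r_*)=\eps'$, $\Lambda\ge r_*^{3/4}$ and $\Lambda\ge c\delta$. For $s\ge r_*$ we have $e\le\min\{\eps',C\delta^2s^{1-n}\}$, so $\sup\Lambda\to0$. By Fubini's theorem $\int_{B_2}e(z,s)\,dz\le C\delta^2/s$. Bounding the supremum by a sum over dyadic values of $s$ gives
\begin{equation}\label{Lam}
\int_{B_2}\Lambda^2dz\le C\delta^2 .
\end{equation}

Lemma~\ref{Lflat}, applied at $(0,z)$, gives a center $p=p(z)$. Lemma~\ref{Lgrowth} then applies at $(p,z)$; let $d$ be the corresponding defect. Over $A$ we have $|y\cdot\nabla u-u/2|+|y\cdot\nu|\le C\delta$, and $\nabla u$ is close to $\nabla u_0$. Changing the center subtracts $p\cdot\nabla u$ and $p\cdot\nu$. Hence, with absolute constants $c_1$ and $C_1$,
\[
c_1|p|/s-C\delta\le d(s)\le C_1|p|/s+C\delta,\qquad2\sigma\le s\le1/2 .
\]
We now fix $\sigma\le\sigma_0/2$ so that $C_0C_1(2\sigma)^{1/4}\le c_1\sigma_0/2$. At $s=2\sigma$, the lower bound and Lemma~\ref{Lgrowth} give the first of the inequalities
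\begin{equation}\label{pd}
|p(z)|\le C\Lambda(z),\qquad d(s)\le C\Lambda(z)s^{-3/4}\quad(r_*\le s\le1/2).
\end{equation}
The second then follows from the same lemma.

\step{2}{The defect does not concentrate}
We claim that, for fixed $\rho\le1/4$,
\begin{equation}\label{nonconc}
\limsup_j\delta^{-2}N(D_\rho\times B_2)\le C\rho .
\end{equation}
Consider first the points with $r_*(z)\le s=|y-p(z)|\le1/2$. By flatness and Lemma~\ref{Lconv}(a), the pair is graphical about $p(z)$ near these points, with scale invariant bounds. In particular $|\nabla u|\le Cs^{-1/2}$. Integrating from $s=1/2$ bounds $|u|$ by a dimensional constant, which we take as $M$. By \eqref{pd},
\[
|y\cdot\nabla u-\bar u/2|\le C\Lambda s^{-1/2},\qquad|y\cdot\nu|\le C\Lambda .
\]
By \eqref{Lam}, these points contribute at most $C\rho\delta^2$ to $N(D_\rho\times B_2)$.

It remains to treat the set $\Sigma=\{|y-p(z)|<r_*(z)\}$. Vitali's lemma gives disjoint balls $\overline{B_{r_i}(z_i)}$, with $r_i=r_*(z_i)$, such that every $z\in B_2$ satisfies $|z-z_i|\le3r_i$ and $r_*(z)\le2r_i$ for some $i$. For this $i$ we have $|p(z)-p(z_i)|\le Cr_i$. Otherwise $K$ would be $\eps$-flat about both edges at the scale $4|p(z)-p(z_i)|$, which is impossible. So the cylinders $\CC_{Cr_i}(p(z_i),z_i)$ cover $\Sigma$, and
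\[
\sum_ir_i^{n-1}\le\mathfrak m(B_3)/\eps'\le C\delta^2 .
\]
On these cylinders $|y|\to0$ uniformly, by \eqref{pd}. Since $N\le4|y|^2\mu+M^2dx$, (K1) gives $N(\Sigma)=o(\delta^2)$. This proves \eqref{nonconc}.

\step{3}{The limit}
Both $p$ and $r_*$ tend to $0$ uniformly. Hence, over compact subsets of $(0,3)\times B_2$, the pairs are graphical about the axis itself, with uniform bounds. By \eqref{nonconc}, \eqref{dict} and Lemma~\ref{Lint}, $\sR X_j$ and $\nabla_zX_j$ are locally bounded in every $C^k$. Integration in $r$, starting from $A$, bounds $X_j$. The first equation in \eqref{EL} bounds its derivatives in $\theta$. So a subsequence converges smoothly to a Jacobi field $X$.

By \eqref{nonconc} and \eqref{dict}, we have $\|\sR X\|_{\CC_2}\le C$ and $\delta^{-2}N(\CC_{3/2})\to2\|\sR X\|^2_{\CC_{3/2}}$. Hardy's inequality
\[
\int_0^2g^2r^2dr\le C\int_0^2(rg_r)^2r^2dr+Cg(2)^2,
\]
applied to $r^{-1/2}w$ and to $\psi$, gives $\|X\|_{\CC_2}\le C$. Lemma~\ref{Lint}, rescaled and summed over dyadic regions, gives $\|\sR X\|_{\CC_{3/2}}\le C\|X\|_{\CC_2}$. The second inequality in \eqref{blow} now follows from Proposition~\ref{Prev}. Finally, divide \eqref{flux} by $\delta_j$ and let $j\to\infty$. The right side has upper limit at most $C_\zeta\sqrt\rho$, so $X$ is admissible.
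\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tdecay}]
We choose $\lambda$ below. It suffices to prove the conclusions along a subsequence of any sequence with $\delta_j\to0$. The assertion about $A'$ is then contained in Proposition~\ref{Pblow}. Let $X$ be the limit field, and let $S$ be the rigid field given by Proposition~\ref{Plin}. Choose $x_j$, $R_j$, $c_j$ with $|x_j|+|R_j-I|+|c_j|\le C\delta_j$ such that the flat front $u_0(R_j^{-1}(\cdot-x_j))+c_j$ is represented by $U_0+\delta_jS+O(\delta_j^2)$. Moving $x_j$ by $O(\delta_j)$ parallel to the axis affects only the error, so we may take $x_j\in\Pi_j$.

The minimizer $u_j(x_j+R_j\,\cdot)-c_j$ is represented, locally away from the axis, by $U_0+\delta_j(X-S)+o(\delta_j)$. By (K1) its tilt in $\CC_1$ is $O(\delta_j^2)$. Its rescalings by $\lambda$ and by $3\lambda$ are therefore normalized for large $j$, with excess at most $C(\lambda)\delta_j^2$. By Proposition~\ref{Plin}, the corresponding rescalings of $X-S$ have squared norm at most $C\lambda$ in $\CC_4$.

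Apply the second inequality in \eqref{blow} to the rescaling by $3\lambda$. That inequality is unchanged when $\delta_j$ is multiplied by a constant, so $C(\lambda)$ does not enter. Together with Lemma~\ref{Lint}, it yields $\limsup\delta_j^{-2}\EE(\tilde u_j)\le C\lambda$, with $C$ independent of $\lambda$. We choose $\lambda$ so that $C\lambda<\lambda^{2\alpha}$.
\end{proof}

\begin{prop}[First order expansion]\label{Pexp}
Let $\delta$ be small. Suppose that, for each $z\in B_1$, the translate $u(\cdot+(0,z))$ is normalized with excess at most $\delta^2$. Then in $\CC_{1/2}$
\[
K=\{y_1\le\gamma_1(z),\ y_2=F(y_1,z)\},\qquad\|\gamma\|_{C^{1,\alpha}}+\|F\|_{C^{1,\alpha}}\le C\delta ,
\]
and the boundary of $K$ consists of the points $x_z=(\gamma(z),z)$. For each $z$ there is a flat front $u^z$, whose slit is the tangent half-hyperplane of $K$ at $x_z$, such that
\begin{equation}\label{exp}
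|D^k(u-u^z)(x')|\le C\delta\,|x'-x_z|^{1/2+\alpha-k},\qquad k=0,1,2,
\end{equation}
for $x'=(y',z')\in\CC_{1/2}$ with $|z'-z|\le|y'-\gamma(z)|$. Here $u^z$ is continued analytically across its slit where necessary.
\end{prop}

\begin{proof}
Iterate Theorem~\ref{Tdecay} from $(0,z)$, always taking for $\Pi$ the original slice. At the $k$th step the center, the rotation and the constant change by at most $C\delta\lambda^{k\alpha}$ times $\lambda^k$, $1$ and $\lambda^{k/2}$, respectively. They converge to limits $x_z$, $R_z$, $c_z$, which define $u^z$. By the last assertion of the theorem, for every $s\le1/4$ the function $s^{-1/2}(u(x_z+sR_z\,\cdot)-c_z)$ is graphical over $A$ and is within $C\delta s^\alpha$ of $U_0$ in $C^2(A)$. This gives \eqref{exp}. It also shows that $K_z$ is a curve of slope $O(\delta)$ ending at $\gamma(z)$. Hence $K$ is a graph as stated, and $|D^2F|\le C\delta|y-\gamma(z)|^{\alpha-1}$.

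Compare $u^z$ and $u^{z'}$ at the scale $s=|x_z-x_{z'}|$, which we may assume is at most $1/4$. The distance to the edge of a flat front $\hat u$ equals $(2\pi|\nabla\hat u|^2)^{-1}$. It follows that the two edges are within $C\delta s^{1+\alpha}$ of each other at this scale. The same holds for the two slits, since both approximate $K$. Therefore $\|\gamma\|_{C^{1,\alpha}}\le C\delta$. The bound on $D^2F$ then gives $\|F\|_{C^{1,\alpha}}\le C\delta$.
\end{proof}

\section{Analyticity of the front}\label{S5}

Let $u$ be as in Proposition~\ref{Pexp}. The substitution $y\mapsto y+\gamma(z)$ would straighten the front, but it would spread the limited smoothness of $\gamma$ away from the axis. Instead we translate each circle $\{|y|=r\}$ by its own vector $\varphi(r,z)$.

Let $\varphi_1(r,z)$ be the harmonic extension to the half-space $\{r>0\}$ of $\chi(2|z|)\gamma_1(z)$. For $r,|z|\le1/4$ set
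\[
\varphi_2=F(-r+\varphi_1,z),\qquad\Phi(y,z)=(y+\varphi(r,z),z),\qquad\omega=u\circ\Phi-u_0 .
\]
Then $\|\varphi\|_{C^{1,\alpha}}\le C\delta$ and $\varphi(0,z)=\gamma(z)$. The map $\Phi$ is bi-Lipschitz and takes $K_0$ to $K$. Our unknown and its weighted gradient are
\[
Y=(\varphi,\omega),\qquad\sD Y=(\nabla'\varphi,\ r^{1/2}\nabla\omega).
\]

The matrix $D\Phi$ depends only on $\theta$ and $\nabla'\varphi$, and $dx=r\,dr\,d\theta\,dz$. The energy therefore takes the form $\int\mathcal F(\theta,\sD Y)\,dr\,d\theta\,dz$, with $\mathcal F$ real analytic for small $\sD Y$. Let $\mathcal A$ be the gradient of $\mathcal F$ in its second argument, except that the components corresponding to $\nabla'\varphi_1$ are replaced by $\nabla'\varphi_1$ itself. Minimality and the harmonicity of $\varphi_1$ give
\begin{equation}\label{weak}
\int\mathcal A(\theta,\sD Y)\cdot\sD Y'\,dr\,d\theta\,dz=0
\end{equation}
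for all smooth $Y'$ with compact support away from the axis. We abbreviate this as $\operatorname{Div}\mathcal A(\theta,\sD Y)=0$.

There is also a boundary condition on the axis. For a small $2\times(m+1)$ matrix $a$, let $\Phi_a$ be the map $\Phi$ associated with the linear function $\varphi$ that has $\nabla'\varphi=a$. Then $\Phi_a(K_0)$ is a half-hyperplane. Let $u_a$ be the flat front near $u_0$ that has this slit and vanishes on its edge. The function $u_a\circ\Phi_a$ is independent of $z$ and homogeneous of degree $1/2$. So
\[
\mathcal V(\theta,a)=r^{1/2}\nabla(u_a\circ\Phi_a-u_0)
\]
depends only on $(\theta,a)$, and it is real analytic. Put $\mathcal B(\theta,a,q)=q-\mathcal V(\theta,a)$.

\begin{lem}\label{Lsmall}
On $\CC_{1/4}$ we have $\|\sD Y\|_\cC\le C\delta$, and $\mathcal B(\theta,\sD Y)=0$ at $r=0$.
\end{lem}

\begin{proof}
Fix $z_0$ and $s$, and let $a=\nabla'\varphi(0,z_0)$. Then $u^{z_0}$ is a translate of $u_a$ plus a constant. Consider the region $s/2\le r\le s$, $|z-z_0|\le s/4$, with norms scaled to its size. There $D\Phi-D\Phi_a$ is $O(\delta s^\alpha)$ in $C^\alpha$. By \eqref{exp} and the chain rule, so is $r^{1/2}\nabla\omega-\mathcal V(\theta,a)$. Since $\nabla'\varphi(0,\cdot)$ has $C^\alpha$ norm at most $C\delta$, both claims follow.
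\end{proof}

Let $\mathcal A'$ and $\mathcal B'$ be the derivatives of $\mathcal A$ and $\mathcal B$ at $\sD Y=0$. Let $\mathcal X$ be the Banach space of pairs $Z=(\varphi,\omega)$ that vanish outside $\CC_{1/8}$, with norm $\|\sD Z\|_\cC$.

\begin{prop}[Schauder estimate at the front]\label{Psch}
If $Z\in\mathcal X$, $g\in\cC$ and $h\in\cC_0$ satisfy
\[
\operatorname{Div}(\mathcal A'\sD Z-g)=0,\qquad\mathcal B'\sD Z|_{r=0}=h,
\]
then $\|\sD Z\|_\cC\le C(\|g\|_\cC+\|h\|_{\cC_0})$.
\end{prop}

\begin{proof}
\step{1}{The equation away from the axis}
To $Z=(\varphi,\omega)$ we associate the field $X$ with
\[
\xi=\omega-\varphi\cdot\nabla_yu_0,\qquad f=-\varphi_2 .
\]
It describes the same infinitesimal change of $(u_0,K_0)$ as $Z$ does. At a critical point the second variation does not depend on the parametrization. Hence $\operatorname{Div}\mathcal A'\sD Z=0$ says exactly that $\varphi_1$ is harmonic and $X$ solves \eqref{Jac}. A nonzero $g$ adds right sides in divergence form. The proof of Lemma~\ref{Lint}, with $k=1$, then gives interior $C^{1,\alpha}$ estimates for $Z$ in terms of $\sup|Z|$ and the $C^\alpha$ norm of $g$.

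\step{2}{Reduction to a seminorm}
The system is invariant under the scaling that gives $\varphi$ degree $1$ and $\omega$ degree $1/2$. Under this scaling, $Z-Z(0,z_0)$ has a blowup $Z^{z_0}$ at each point $(0,z_0)$, with $\sD Z^{z_0}=(\sD Z)_0(\theta,z_0)$. It solves the equation with $g$ replaced by $g_0(\theta,z_0)$. Define
\[
[Z]=\sup\frac{|\sD Z(r,\theta,z)-(\sD Z)_0(\theta,z_0)|}{(r+|z-z_0|)^\alpha}.
\]
Apply the rescaled interior estimates to $Z-Z^{z_0}$, minus a constant, on regions $\{r\sim s,\ |z-z_0|\le s\}$. The boundary condition expresses $(\sD Z)_0$ in terms of $\nabla'\varphi(0,\cdot)$ and $h$. Since $Z$ has compact support, we obtain
\[
\|\sD Z\|_\cC\le C\big([Z]+\|g\|_\cC+\|h\|_{\cC_0}\big).
\]

\step{3}{Compactness}
If the proposition fails, there are $Z_j$ with $[Z_j]=1$ and $g_j,h_j\to0$. Choose points at which the quotient defining $[Z_j]$ exceeds $1/2$, and let $s_j=r+|z-z_0|$ for these points. Rescale $Z_j-Z_j(0,z_0)$ at $(0,z_0)$ by $s_j$, subtract $Z_j^{z_0}$, and divide by $s_j^\alpha$. By Step 2 the weighted gradients subconverge, locally uniformly up to $r=0$. The limit $Z$ is defined on the whole space and solves the problem with $g=0$ and $h=0$. It satisfies
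\[
[Z]\le1,\qquad Z(0)=0,\qquad(\sD Z)_0(\cdot,0)=0,\qquad\sD Z\not\equiv0 .
\]

\step{4}{A Liouville theorem}
Let $X$ be the Jacobi field of $Z$. Differentiate $u_a\circ\Phi_a$ at $a=0$. The boundary condition then says that, for each $z$,
\[
\omega=\omega(0,z)+r\varphi_r(0,z)\cdot\nabla_yu_0+\partial_r\varphi_2(0,z)\,u_{0\theta}+O(r^{1/2+\alpha}).
\]
Consequently $X=S(z)+O(r^{1/2+\alpha})$, with the corresponding bound for first derivatives in $(r,\theta)$. Here $S(z)\in\cS$ consists of the constant $\omega(0,z)$, the translation by $\varphi(0,z)$, and the rotation by the angle $-\partial_r\varphi_2(0,z)$. By Lemma~\ref{Lplanar}(c) the linearized fluxes of $X$ are $O(r^\alpha)$, so $X$ is admissible.

Since $|\sD Z|\le C|x|^\alpha$, we have $\|X\|^2_{\CC_R}\le CR^{n+1+2\alpha}$. Apply Proposition~\ref{Plin} at scale $R$. For fixed $s$, the squared distance in $\CC_s$ from $X$ to the rigid fields is at most $Cs^{n+2}R^{2\alpha-1}$. This tends to $0$ as $R\to\infty$, so $X$ is rigid. The normalization at the origin forces $X=0$. Thus $\varphi_2=0$ and $\varphi_1(0,\cdot)=0$. The harmonic function $\varphi_1$ is $O(|x|^{1+\alpha})$, so it vanishes, by odd reflection and Liouville's theorem. Finally $\omega=\xi=0$. This contradicts Step 3.
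\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
\step{1}{Localization}
Fix a small $\delta$. By Lemma~\ref{Lconv}(b) and the bound $T(D_\rho\times B_4)\le C\rho$, we can choose $s_0$ and then $\eps$ as follows. For $|z|\le1/2$, the rescaling of $u$ at $(0,z)$ by $s_0$ satisfies the hypothesis of Proposition~\ref{Pexp}, after a change of sign and the addition of a constant. Lemma~\ref{Lconv}(a) describes $K$ in $\{r\ge s_0/4\}$. So only analyticity remains to be proved, and it is enough to prove it at $z=0$ in the setting of this section.

\step{2}{Translation as a parameter}
Let $\varrho(r,z)$ be smooth, equal to $1$ near the origin, and supported in $\CC_{1/8}$. For small $t\in\RR^m$ put
\[
\Psi_t(r,\theta,z)=(r,\theta,z+t\varrho(r,z)),\qquad Y_t=Y\circ\Psi_t,\qquad Z_t=Y_t-Y .
\]
By Lemma~\ref{Lsmall}, $Z_t\in\mathcal X$ and $\|Z_t\|_{\mathcal X}\le C\delta$. The chain rule gives $(\sD Y)\circ\Psi_t=M_t\,\sD Y_t$. The matrix $M_t$ is rational in $t$ and smooth in $(r,\theta,z)$, and it equals $I$ for $t=0$ and outside $\CC_{1/8}$. For $Z\in\mathcal X$ let $q=M_t\,\sD(Y+Z)$, and define
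\[
\mathscr F(Z,t)=\Big(\det D\Psi_t\;M_t^T\mathcal A(\theta,q)-\mathcal A(\theta,\sD Y),\ \ \mathcal B(\theta,q)|_{r=0}\Big).
\]
Both components vanish outside $\CC_{1/8}$, and we extend them by zero. We regard $\mathscr F$ as a map into $(\cC/\mathcal N)\times\cC_0$, where $\mathcal N$ is the closed subspace $\{g:\operatorname{Div}g=0\}$. Since $\cC$ is a Banach algebra, $\mathscr F$ is analytic. Changing variables in \eqref{weak} and using Lemma~\ref{Lsmall}, we find that $\mathscr F(Z_t,t)=0$.

\step{3}{Conclusion}
For $\|Z\|_{\mathcal X}+|t|\le C\delta$, the derivative $D_Z\mathscr F$ differs by $O(\delta)$ from the operator of Proposition~\ref{Psch}. If $\delta$ is small, it follows that in this range
\[
\|\mathscr F(Z,t)-\mathscr F(Z',t)\|\ge c\|Z-Z'\|_{\mathcal X}.
\]
By Lemma~\ref{Lan}, the map $t\mapsto Z_t\in\mathcal X$ is analytic near $0$. Near the origin $Y_t(r,\theta,z)=Y(r,\theta,z+t)$. Evaluate $Y_t$ and $\sD Y_t$ at $r=0$, $z=0$. This shows that $\gamma(t)=\varphi(0,t)$, $\nabla'\varphi(0,t)$ and $u(x_t)=\omega(0,t)$ are analytic in $t$. The matrix $\nabla'\varphi(0,t)$ determines the tangent hyperplane of $K$ at $x_t$, so the proof is complete.
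\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
\step{1}{Analytic coordinates}
By the previous proof, all $z$-derivatives of $\sD Y$ belong to $\cC$ near the origin. Thus $\nabla_z^k(\sD Y-(\sD Y)_0)=O(r^\alpha)$. By Lemma~\ref{Lconv}(a), the derivatives of this function in $(\log r,\theta)$, of any order, are $O(r^{-k})$. Interpolation gives $\sD Y-(\sD Y)_0=\cO(r^a)$ for $0<a<\alpha$.

Let $B(z)$ be the analytic $2\times2$ matrix near $I$ such that $u^z(\gamma(z)+B(z)y,z)=u_0(y)+c_z$. We use the coordinates $(y,z)\mapsto(\gamma(z)+B(z)y,z)$. The Euclidean gradients of the new coordinate functions $y_1,y_2$ are orthonormal on $\Gamma$. Let $\tilde c$ be the composition of $u|_\Gamma$ with the nearest point projection onto $\Gamma$. It is smooth, and $\nabla\tilde c\cdot\nabla y_i=O(r)$.

Represent $(u-\tilde c,K)$ in the new coordinates as a graphical pair $U_0+X$. The passage between the old and the new variables $(\log r,\theta,z)$ has bounded derivatives of all orders, as does its inverse. Hence $X=\cO(r^{1/2+a})$.

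\step{2}{Expansion}
Suppose that $X=\cO(r^{1/2+a})$ for some $a\in(0,1)$. The Euler--Lagrange equations then become the planar system \eqref{planar} for $X$, with right side
\[
r^{3/2}G(\theta,z)+\cO(r^{3/2+a})+\cO(r^2)+\cO(r^{1/2+2a}),
\]
where $G$ is smooth. The first two terms come from the $z$-derivatives and from the variation of the metric; each of these gains a factor $r$. The third comes from $\tilde c$, and the fourth from the terms that are at least quadratic in $X$.

There is no exponent in $(1/2,3/2)$. By Lemma~\ref{Lplanar}(b), applied also to the $z$-derivatives, we may replace $a$ by any number below $\min\{2a,1\}$. After finitely many steps $a>3/4$, and the right side is $r^{3/2}G+\cO(r^2)$. The function $\eta=r^{-1/2}f$ occurs only in the even part of the system. For that part, $\kappa_1$ is the only exponent in $(1/2,2]$, and it is simple. Subtract the solution of degree $3/2$ with right side $r^{3/2}G$ and apply Lemma~\ref{Lplanar}(b) once more. This gives
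\[
\eta=a_0(z)r^{3/2}+a_1(z)r^{\kappa_1}+\cO(r^{a'})\qquad\text{for every }a'<2 .
\]
Multiplying by $r^{1/2}$ gives the stated expansion, which shows that $f\in C^{2,\beta}$.
\end{proof}

\appendix
\section{Auxiliary results}\label{SA}

We first study \eqref{Jac} in a slice. With $t=\log r$ and $\eta=r^{1/2}\psi$, the planar system is
\begin{equation}\label{planar}
\begin{gathered}
\xi_{tt}+\xi_{\theta\theta}=g_1,\qquad\xi_\theta(\pm\pi)\mp\tfrac b2\eta_t=g_2^\pm,\\
\eta_{tt}-\tfrac14\eta-b\big(\xi_t(\pi)+\xi_t(-\pi)\big)=g_3 .
\end{gathered}
\end{equation}
It splits into a Neumann problem for the odd part of $\xi$, and a system for the even part of $\xi$ together with $\eta$. A \emph{mode} with \emph{exponent} $\kappa$ is a nonzero solution with $g=0$ of the form $e^{\kappa t}$ times a polynomial in $t$. The fields
\[
X_\kappa:\qquad\xi=-\tfrac b2r^\kappa\cos\kappa\theta,\qquad\eta=r^\kappa\sin\pi\kappa
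\]
solve \eqref{planar} with $g_1=g_2^\pm=0$ and $g_3=r^\kappa P(\kappa)$. Let $\cS$ be the span of the constant $X_0$, the rotation $X_{1/2}$, and the two translations $X_{-1/2}$ and $(\xi,\eta)=(r^{-1/2}\sin(\theta/2),0)$.

Let $\ell_i$ be the linearization of $\cJ_i$ at $U_0$. With $\dot g=\xi_{y_1}-i\xi_{y_2}$,
\begin{gather*}
\ell_0=\int_{\partial D_r}(w_r-u_{0\theta}\psi_r),\qquad\ell_1-i\ell_2=b\oint y^{-1/2}\dot g\,dy+if_r,\\
\ell_3=r^2\psi_r-b\operatorname{Im}\oint y^{1/2}\dot g\,dy .
\end{gather*}

\begin{lem}[The planar problem]\label{Lplanar}\hfill
\begin{enumerate}
\item[(a)] The exponents of the odd part are the numbers in $\frac12+\mathbb Z$, and those of the even part are the zeros of $P$. These zeros are real. Those in $[-1,2]$ are $0$, $\pm\frac12$, and a simple zero $\kappa_1\in(3/2,2)$.
\item[(b)] Let $a<a'<a''$, where $a$ and $a'$ are not exponents. A solution with $g=0$ that is $\cO(r^a)$ on $(0,\infty)$ vanishes. If $X=\cO(r^a)$ and $g=\cO(r^{a''})$ as $r\to0$, then $X$ is a sum of modes with exponents in $(a,a')$ and a remainder $\cO(r^{a'})$. Both depend linearly and continuously on $(X,g)$.
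\item[(c)] On the span of the modes with exponents $0$ and $\pm\frac12$, the fluxes $\ell_i$ are independent of $r$, and their common kernel is $\cS$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The first statement follows by separating variables. Take the partial fraction expansion of $\pi\kappa\cot\pi\kappa$ and subtract its first order Taylor polynomial in $\kappa^2$ at $1/4$. This gives
\[
P(\kappa)=-\frac4{\pi^2}\Big(\kappa^2-\frac14\Big)^2\sin\pi\kappa\ \sum_{k\ge1}\frac{k^2}{(k^2-\frac14)^2(k^2-\kappa^2)} .
\]
The sum is not real unless $\kappa^2$ is real. It is positive for $\kappa^2<1$, and it has positive derivative in $\kappa^2$ between its poles. Finally, $P$ does not vanish at nonzero integers, and $P(3/2)<0<P(2)$.

(b) This is Kondrat'ev's argument \cite{Ko}. Replacing $\partial_t$ by $\kappa$ turns \eqref{planar} into a boundary value problem in $\theta$. Its inverse is meromorphic in $\kappa$, with poles at the exponents. The inverse grows at most polynomially in vertical strips, because eliminating $\xi$ leaves the factor $P(\kappa)/\sin\pi\kappa\sim\kappa^2$ in front of $\eta$. The first claim follows by taking the Fourier transform of the tempered distribution $e^{-at}X$. For the second, cut off $X$, take its Laplace transform, and move the contour of inversion to $\operatorname{Re}\kappa=a'$.

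(c) The function $P$ has a simple zero at $0$ and double zeros at $\pm1/2$. Hence the modes in question are spanned by $\cS$ and the four fields
\[
X^0:\ (\xi,\eta)=\Big(-\frac t{8b},1\Big),\qquad X^1:\ (\xi,\eta)=(u_0,0),\qquad X^{2},X^3=\partial_\kappa X_\kappa\big|_{\kappa=\pm1/2}.
\]
Direct computation gives $\ell_0(X_\kappa)=\ell_1(X_\kappa)=0$ and
\[
\ell_2(X_\kappa)=-r^{\kappa-1/2}\frac{P(\kappa)}{\kappa-1/2},\qquad\ell_3(X_\kappa)=r^{\kappa+1/2}\frac{P(\kappa)}{\kappa+1/2}.
\]
Moreover $\ell_0(X^0)=b-\pi/(4b)\ne0$ and $\ell_1(X^1)=2$. The other fluxes of $X^0$ and $X^1$ vanish, as do all fluxes of the odd translation. So the fluxes vanish on $\cS$, and the matrix $\ell_i(X^k)$ is constant, diagonal and invertible.
\end{proof}

\begin{defn}\label{Dadm}
A Jacobi field $X$ is \emph{admissible} in $\CC_R$ if $\|X\|_{\CC_R}<\infty$ and
\[
\lim_{\rho\to0}\iint\zeta\,\chi_\rho'\,\ell_i(X)\,dr\,dz=0\qquad\text{for all }\zeta\in C_c^\infty(B_R),\quad i=0,\dots,3 .
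\]
It is \emph{rigid} if $X=S_0+\sum_iz_iS_i$, where $S_0\in\cS$ and $S_1,\dots,S_m$ are translations.
\end{defn}

The rigid fields are the derivatives at $U_0$ of families of flat fronts. The next result plays the role that the classification of homogeneous solutions on the slit domain plays in \cite{GPPS}.

\begin{prop}[Decay of Jacobi fields]\label{Plin}
If $X$ is admissible in $\CC_2$, there is a rigid field $S$ with $\|S\|_{\CC_2}\le C\|X\|_{\CC_2}$ and
\[
\|X-S\|_{\CC_\lambda}^2\le C\lambda^{n+2}\|X\|_{\CC_2}^2,\qquad0<\lambda\le1 .
\]
\end{prop}

\begin{proof}
\step{1}{Expansion at the axis}
Suppose first that all $z$-derivatives of $X$ have finite norm on smaller cylinders. Their norms on slices are then locally bounded in $z$, so Lemma~\ref{Lint} gives $X=\cO(r^{-1})$. In each slice $X$ solves \eqref{planar}, with right side $-r^2\Delta_zX=\cO(r)$. By Lemma~\ref{Lplanar}(b), $X$ is a sum of modes with exponents $0,\pm\frac12$ and a term $\cO(r^{3/4})$. The fluxes of this last term tend to $0$ with $r$. By admissibility and Lemma~\ref{Lplanar}(c), the sum of modes lies in $\cS$. The right side is then $\cO(r^{3/2})$, and so
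\begin{equation}\label{axis}
X=S(z)+\cO(r),\qquad S(z)\in\cS\ \text{ smooth in }z .
\end{equation}

\step{2}{A Caccioppoli inequality}
The planar second variation is $\int|\cG X|^2dy$, where
\[
\cG X=\big(w_r-u_{0\theta}\psi_r,\ r^{-1}w_\theta-\tfrac12u_0\psi_r\big).
\]
Let $\cG'X=(\xi,-\frac12u_0\psi)$ and $\mathfrak b_r(X,X')=\int_{\partial D_r}\cG X\cdot\cG'X'$. Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the scalar product and norm on a slice, so that $\|X\|^2=\int|\cG'X|^2dy$. Integration by parts and \eqref{Jac} give, for any smooth $X'$,
\begin{equation}\label{green}
\int_{D_R\setminus D_\rho}\cG X\cdot\cG X'=\langle\Delta_zX,X'\rangle_{D_R\setminus D_\rho}+\mathfrak b_R(X,X')-\mathfrak b_\rho(X,X').
\end{equation}
Fix $z$. Let $V$ be the translation part of $S(z)$, regarded as a planar Jacobi field. Let $\phi(r)$ be a cutoff that equals $1$ near $0$. We claim that
\begin{equation}\label{pos}
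\langle\Delta_zX,\phi^2X\rangle+\|\phi'X\|^2=\int_{\RR^2}|\cG(\phi X-V)|^2\ge0 .
\end{equation}
Indeed, pointwise
\[
|\cG(\phi X-V)|^2=\cG X\cdot\cG(\phi^2X)+|\phi'\cG'X|^2-\cG V\cdot\cG(2\phi X-V).
\]
Apply \eqref{green} to $X$ and to $V$. The boundary term at $R$ is $O(1/R)$. The boundary term at $\rho$ is $\mathfrak b_\rho(V,X-V)-\mathfrak b_\rho(X-V,X)$. The operator $\cG$ annihilates $X_0$ and $X_{\pm1/2}$. So $\cG(X-V)=O(1)$ by \eqref{axis}, and $\mathfrak b_\rho(X-V,X)=O(\rho^{1/2})$. For the same reason only the odd translation contributes to $\cG V$, and therefore $\mathfrak b_\rho(V,X_0)=\mathfrak b_\rho(V,X_{1/2})=0$ by parity. Hence also $\mathfrak b_\rho(V,X-V)=O(\rho^{1/2})$. This proves \eqref{pos}.

Multiply \eqref{pos} by $\zeta(z)^2$ and integrate by parts in $z$. We obtain
\[
\int\zeta^2\|\phi\nabla_zX\|^2dz\le C\int\big(\zeta^2\|\phi'X\|^2+|\nabla\zeta|^2\|\phi X\|^2\big)\,dz .
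\]

\step{3}{Conclusion}
The mollifications of $X$ in $z$, and their $z$-derivatives, are admissible and satisfy the assumption of Step 1. Iterating Step 2 and removing the mollification gives $\|\nabla_z^kX\|_{\CC_{3/2}}\le C_k\|X\|_{\CC_2}$. So \eqref{axis} holds for $X$ itself in $\CC_1$, with bounds proportional to $\|X\|_{\CC_2}$. Let $S$ be $S(0)$ plus the linear Taylor term of the translation part of $S(z)$. For the field $X-S$,
\[
|\xi|+|\eta|\le C\big(r+|z|+|z|^2r^{-1/2}\big)\|X\|_{\CC_2},
\]
and integration over $\CC_\lambda$ finishes the proof.
\end{proof}

The last lemma is a form of the analytic implicit function theorem that does not require surjectivity.

\begin{lem}\label{Lan}
Let $\mathscr F(Z,t)$ be an analytic map, with values in a Banach space, defined for $Z$ in a ball about $0$ of a Banach space and for $t$ near $0\in\RR^m$. Suppose that $\|\mathscr F(Z,t)-\mathscr F(Z',t)\|\ge c\|Z-Z'\|$ for some $c>0$. If $Z_0=0$ and $\mathscr F(Z_t,t)=0$ for all small $t$, then $t\mapsto Z_t$ is analytic near $0$.
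\end{lem}

\begin{proof}
The operator $L=D_Z\mathscr F(0,0)$ is an isomorphism onto a closed subspace $\mathcal R$, and $Z_t=O(|t|)$. Write the equation as $LZ_t=H(Z_t,t)$, where $H$ is analytic, $H(0,0)=0$ and $D_ZH(0,0)=0$. Suppose that $Z_t=p_k(t)+O(|t|^{k+1})$ for a polynomial $p_k$ of degree at most $k$. Then $LZ_t=H(p_k(t),t)+O(|t|^{k+2})$. So $LZ_t$ has a Taylor expansion of order $k+1$, whose coefficients lie in $\mathcal R$ because $\mathcal R$ is closed. Applying $L^{-1}$ gives $p_{k+1}$. The coefficients obey the same recursion as in the implicit function theorem, so their series converges by Cauchy's method of majorants. Its sum solves $\mathscr F=0$, and it equals $Z_t$ by injectivity.
\end{proof}

\end{document}
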